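\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=25truemm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\Wick#1{\mathord{{:}{#1}{:}}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\FC}{\mathfrak FC_b^\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\title[Maximal dissipativity for all $P(\Phi)_2$ Gibbs measures]{Maximal dissipativity for the Dirichlet operators of all $P(\Phi)_2$ Gibbs measures on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Euclidean quantum field theory, stochastic quantization, Dirichlet operator, Gibbs measure, optimal transport}
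\subjclass[2020]{81S20, 60H15, 47D07, 35R60}

\begin{document}

\begin{abstract}
We prove that smooth cylindrical functions form a core in $L^p$, $1\le p<\infty$, for the generator of the stochastic quantization of the $P(\Phi)_2$ model on the plane. The interaction is any coercive polynomial of degree at least four, in any number of components. The measure is any Gibbs measure, with no temperedness or moment assumption, or more generally any infinitesimally invariant measure of finite local energy. For Gibbs measures this gives essential self-adjointness and Markov uniqueness. Nagoji recently proved these properties for the scalar quartic interaction and a limit of cutoff measures. Our proof does not use the linearized equation. It combines a transport estimate with logarithmic cost for signed solutions of the adjoint equation with a local a priori bound.
\end{abstract}

\maketitle
\tableofcontents

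\section{Introduction}\label{sec:intro}

A $P(\Phi)_2$-measure with $d\ge1$ components is a probability measure on $\cD'=\cD'(\R^2;\R^d)$ with the formal expression
\[
 \mu(d\phi)=\frac1Z\exp\Big(-\int_{\R^2}\Wick{P(\phi)}\,dx\Big)\mu_0(d\phi),
\]
where $\mu_0$ is the law of $d$ independent free fields with covariance $(1-\Delta)^{-1}$. Throughout, $P:\R^d\to\R$ is a polynomial of degree $n\ge4$ whose homogeneous part of degree $n$ is strictly positive away from the origin. For $d=1$, this is any polynomial of degree at least four that is bounded below. Because of phase transitions, one $P$ may correspond to many measures. They share the stochastic quantization equation
\[
 \partial_t\Phi=\tfrac12(\Delta-1)\Phi-\tfrac12\Wick{\nabla P(\Phi)}+\partial_tW,
\]
with $\partial_tW$ a space-time white noise, and its Kolmogorov operator
\begin{equation}\label{eq:op}
 \cL F(\phi)=\tfrac12\operatorname{Tr}_{L^2}D^2F(\phi)-\tfrac12DF(\phi)\big[(1-\Delta)\phi+\Wick{\nabla P(\phi)}\big].
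\end{equation}
The domain of $\cL$ is the space $\FC$ of functions $F(\phi)=f(\langle\phi,l_1\rangle,\dots,\langle\phi,l_m\rangle)$, where $l_i\in C_c^\infty(\R^2;\R^d)$ and $f$ is smooth and bounded together with all its derivatives. Wick polynomials are defined by mollification in Section~\ref{sec:wick}.

We first specify the measures. Let $O$ be an open disc or $\R^2$. We call a probability measure $\mu$ on $\cD'$ \emph{stationary in $O$} if it is infinitesimally invariant and has finite local energy there, in the following sense.
\begin{enumerate}
\item[(S1)] For $\mu$-a.e.\ $\phi$, the limit defining $\Wick{\nabla P(\phi)}$ exists in $\cD'(O)$.
\item[(S2)] $\int\big(\|\chi\phi\|_{H^{-1}}^2+\|\chi\Wick{\nabla P(\phi)}\|_{H^{-1}}^2\big)\,d\mu<\infty$ for each $\chi\in C_c^\infty(O)$.
\item[(S3)] $\int\cL F\,d\mu=0$ for each $F\in\FC$ whose test functions $l_i$ are supported in $O$.
\end{enumerate}
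If $O=\R^2$, we simply say that $\mu$ is \emph{stationary}. No symmetry and no condition at spatial infinity are imposed.

For bounded $\Lambda\subset\R^2$, put $V_\Lambda=\int_\Lambda\Wick{P(\phi)}\,dx$. We call $\mu$ a \emph{Gibbs measure} if, for every open disc $\Lambda$, the law of $\phi|_\Lambda$ is the same under $\mu$ as under $\rho_\Lambda e^{-V_\Lambda}\mu_0$, for some $\rho_\Lambda\ge0$ satisfying
\begin{equation}\label{eq:rho}
 \rho_\Lambda(\phi+h)=\rho_\Lambda(\phi)\quad\mu_0\text{-a.e., for each }h\in C_c^\infty(\Lambda;\R^d).
\end{equation}
This includes the solutions of the Dobrushin--Lanford--Ruelle equations in the sense of \cite{GRS75}, for which $\rho_\Lambda$ depends only on the field on $\partial\Lambda$. A \emph{cutoff limit} is a limit, in the sense of finite-dimensional distributions, of measures $Z_k^{-1}e^{-V_{\Lambda_k}}\mu_0$, where every disc is contained in $\Lambda_k$ for large $k$.

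For both kinds of measure we will prove that
\begin{equation}\label{eq:ibp}
 \mathcal E(F,G):=\frac12\int\langle DF,DG\rangle_{L^2}\,d\mu=-\int F\,\cL G\,d\mu,\qquad F,G\in\FC.
\end{equation}
The closure of $\mathcal E$ is then a Dirichlet form whose generator extends $\cL$; see \cite{AR91}. The uniqueness problem asks whether other generators extend $\cL$. One says that $\cL$ is \emph{$L^p(\mu)$-unique} if exactly one $C_0$-semigroup on $L^p(\mu)$ has a generator extending it. For dissipative $\cL$, this holds as soon as $(a-\cL)\FC$ is dense for some $a>0$, that is, as soon as the closure $\bar\cL_p$ is maximal dissipative. In the symmetric case, $L^2$-uniqueness means essential self-adjointness, and it implies \emph{Markov uniqueness}, which is uniqueness among symmetric Markov semigroups. We refer to \cite[Chapter~1]{Ebe99} for these facts.

In one space dimension, uniqueness in infinite volume was obtained in \cite{KR07,AKR12}. In two dimensions, the results of \cite{LR98,DT00,AKMR23} concern equations with a smoothed noise. For the operator \eqref{eq:op} with general scalar $P$, R\"ockner, Zhu and Zhu \cite{RZZ17} recorded Markov uniqueness as a long-standing open problem, and proved it within the class of quasi-regular Dirichlet forms. Da Prato and Debussche \cite{DD20} proved maximal dissipativity for the $\Phi^4_2$ model on the torus. The closest result to ours, and to our knowledge the strongest on the plane, is due to Nagoji \cite[Theorem~1.1]{Nag26}. It gives maximal dissipativity in all $L^p$, $1\le p<\infty$, when $d=1$, $P(y)=\lambda y^4/4$ and $\mu$ is the cutoff limit considered in \cite{RZZ17}.

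The proof in \cite{Nag26} rests on moment bounds for the linearized equation, in the spirit of \cite{KT25,DHYZ25}. It is noted in \cite{DHYZ25} that the method of that paper extends to scalar polynomials and to the $O(N)$ model. Such arguments exploit a lower bound on the Hessian of $P$. In our class there need not be one, as $P(y)=y_1^4+y_2^4+7y_1^2y_2^2$ shows.

We argue on the dual side instead. A function orthogonal to $(a-\cL)\FC$ defines a signed solution of the adjoint equation, and we estimate the cost of transporting its positive part to its negative part, with a logarithmic cost function. This device is due to Seis \cite{Sei17}, who built on Crippa and De Lellis \cite{CDL08}; see \cite{RZ10,LL17,NSS21} for logarithmic estimates for finite-dimensional equations with diffusion. Two points make it work for a singular equation in infinite volume. First, we measure distances in a norm built from the heat semigroup, whose dissipation forces coupled fields to differ by a H\"older function. Second, Wick polynomials satisfy a two-point Lipschitz bound along such differences, of the kind used by Haj\l asz \cite{Haj96} to describe Sobolev functions. Because the cost is logarithmic, polynomial moments of the Lipschitz constants suffice.

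These moments come from a local energy estimate. It follows the decomposition of \cite{DPD03} and the energy method of \cite{MW17,TW18}, and, like the bound of Moinat and Weber \cite{MoW20}, it is independent of the boundary data. The comparison of a stationary weak solution with the Ornstein--Uhlenbeck process is taken from \cite{RZZ17}. For non-singular equations on the line, moment conditions on Gibbs measures were recently removed in \cite{BDV26}.

Our main results are the following.

\begin{thm}\label{thm:main}
Let $\mu$ be a stationary measure and $1\le p<\infty$. Then $(\cL,\FC)$ is a densely defined dissipative operator in $L^p(\mu)$, and its closure $\bar\cL_p$ is maximal dissipative: $a-\bar\cL_p$ is surjective for every $a>0$.
\end{thm}

\begin{thm}\label{thm:gibbs}
Every Gibbs measure and every cutoff limit is stationary and satisfies \eqref{eq:ibp}. In particular, Theorem~\ref{thm:main} applies to all of them.
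\end{thm}

\begin{rem}
Since \eqref{eq:ibp} determines $\cL$, the case $d=1$, $P(y)=\lambda y^4/4$ contains \cite[Theorem~1.1]{Nag26}. For Gibbs measures we assume nothing beyond the definition. For other infinitesimally invariant measures, the local condition {\rm(S2)} is stronger than the integrability needed to state {\rm(S3)}, and we do not know whether it can be dropped.
\end{rem}

By the facts from \cite{Ebe99} recalled above, the two theorems have the following consequences.

\begin{cor}[$L^p$-uniqueness]
Let $\mu$ be stationary and $1\le p<\infty$. Exactly one $C_0$-semigroup on $L^p(\mu)$ has a generator extending $(\cL,\FC)$. It is a contraction semigroup, and its generator is $\bar\cL_p$.
\end{cor}

\begin{cor}[Essential self-adjointness and Markov uniqueness]
For every Gibbs measure and every cutoff limit $\mu$, the operator $(\cL,\FC)$ is essentially self-adjoint in $L^2(\mu)$, and Markov uniqueness holds.
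\end{cor}

Section~\ref{sec:pre} fixes notation and recalls standard estimates. In Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} from two propositions, which are proved in Sections~\ref{sec:transport} and~\ref{sec:apriori}. Theorem~\ref{thm:gibbs} is proved in Section~\ref{sec:gibbs}.

\section{Preliminaries}\label{sec:pre}

\subsection{Weighted function spaces}
We write $B^s_{m,q}$ for the Besov spaces on $\R^2$ and $\cC^s=B^s_{\infty,\infty}$.

\begin{lem}\label{lem:besov}
\begin{enumerate}
\item[(i)] If $0<\alpha<\theta<1$, then $|\langle f,g\rangle|\lesssim\|f\|_{\cC^{-\alpha}}\|g\|_{B^\alpha_{1,1}}$ and $\|g\|_{B^\alpha_{1,1}}\lesssim\|g\|_{L^1}^{1-\theta}\|g\|_{W^{1,1}}^\theta$.
\item[(ii)] If $0<\alpha<\beta$ and $1\le m\le\infty$, then $\|fg\|_{\cC^{-\alpha-2/m}}\lesssim\|f\|_{\cC^{-\alpha}}\|g\|_{B^\beta_{m,\infty}}$.
\item[(iii)] If $2\le m<\infty$, then $\|g\|_{B^{1/m}_{m,\infty}}^m\lesssim\|g\|_{W^{1,3/2}}\|g\|_{L^{3(m-1)}}^{m-1}$.
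\end{enumerate}
\end{lem}
\begin{proof}
Parts (i) and (ii) follow from the usual duality, interpolation, product and embedding theorems \cite[Chapter~2]{BCD11}. For (iii), apply H\"older's inequality $\|f\|_{L^m}^m\le\|f\|_{L^{3/2}}\|f\|_{L^{3(m-1)}}^{m-1}$ to $f=g$ and to $f=g(\cdot+h)-g$, and use the characterization of $B^{1/m}_{m,\infty}$ by differences.
\end{proof}

Fix a smooth $\psi\ge0$, supported in $[-\frac34,\frac34]^2$, whose translates $\psi_z=\psi(\cdot-z)$, $z\in\mathbb Z^2$, sum to one. The function $\chi_z=\sum_{|z'-z|_\infty\le1}\psi_{z'}$ equals one on $z+[-\frac54,\frac54]^2$. For $s\in\R$, define
\[
 \|f\|_s=\sum_{z\in\mathbb Z^2}e^{-|z|}\|\psi_zf\|_{\cC^s}\in[0,\infty].
\]
This is a supremum of countably many pairings with test functions, so it is measurable and lower semicontinuous on $\cD'$.

\subsection{Heat semigroup and approximation operators}
Put $A=\frac12(\Delta-1)$.

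\begin{lem}\label{lem:heat}
For $s\le s'$ and $0<t\le1$,
\[
 \|Af\|_{s-2}\lesssim\|f\|_s,\qquad \|e^{tA}f\|_{s'}\lesssim t^{-(s'-s)/2}\|f\|_s.
\]
If $0<s'-s\le2$, then also $\|e^{tA}f-f\|_s\lesssim t^{(s'-s)/2}\|f\|_{s'}$.
\end{lem}
\begin{proof}
The first bound follows from $\psi_zAf=\psi_zA(\chi_zf)$. The second follows by summing
\[
 \|\psi_ze^{tA}\psi_{z'}f\|_{\cC^{s'}}\lesssim t^{-(s'-s)/2}e^{-2|z-z'|}\|\psi_{z'}f\|_{\cC^s}.
\]
For $|z-z'|\le4$, this is the Schauder estimate. For $|z-z'|>4$, it holds because each derivative of the heat kernel is $O(e^{-2|z-z'|})$ between the two supports, uniformly in $t\le1$. For the last bound, integrate $\|Ae^{rA}f\|_s\lesssim r^{-1+(s'-s)/2}\|f\|_{s'}$ over $r\in(0,t)$.
\end{proof}

\begin{lem}\label{lem:Q}
There are operators $Q_k$, each a finite sum of maps $f\mapsto\langle f,l\rangle e$ with $l,e\in C_c^\infty$, such that $\|Q_kf\|_{s-3}\lesssim\|f\|_s$ uniformly in $k$, and $\|Q_kf-f\|_{s-3}\to0$ whenever $\|f\|_s<\infty$.
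\end{lem}
\begin{proof}
Take $Q_kf=\sum_{|z|\le k}\chi_zS_k^z(\psi_zf)$, where $S_k^z$ is the $k$th Fourier partial sum on the torus $z+[-2,2]^2$. On this torus $\cC^s\subset H^{s-1}\subset\cC^{s-3}$, and the $S_k^z$ are contractions converging strongly to the identity in $H^{s-1}$.
\end{proof}

\subsection{Wick polynomials}\label{sec:wick}
Fix a radial $\varrho\in C_c^\infty(B(0,1))$ with integral one, and let $\phi_\eps=\eps^{-2}\varrho(\cdot/\eps)*\phi$. The parameter $\eps$ always runs through $\{2^{-j}\}_{j\ge1}$. Let $C_\eps$ be the $\mu_0$-variance of one component of $\phi_\eps(0)$. For a polynomial $Q$ on $\R^d$, set
\[
 \Wick{Q(\phi_\eps)}=\big(e^{-C_\eps\Delta_y/2}Q\big)(\phi_\eps),\qquad \Wick{Q(\phi)}=\lim_{\eps\to0}\Wick{Q(\phi_\eps)},
\]
whenever the limit exists in the sense of distributions. Taylor's formula gives, with $\kappa$ running over multi-indices,
\begin{equation}\label{eq:binom}
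 \Wick{Q(\phi_\eps+h_\eps)}=\sum_\kappa\frac1{\kappa!}\Wick{\phi_\eps^\kappa}\,\partial^\kappa Q(h_\eps)=\sum_\kappa\frac1{\kappa!}\Wick{\partial^\kappa Q(\phi_\eps)}\,h_\eps^\kappa .
\end{equation}

We use two classical facts about the free field.

\begin{lem}\label{lem:free}
\begin{enumerate}
\item[(i)] For every polynomial $Q$, $\chi\in C_c^\infty$, $\alpha>0$ and $m<\infty$, there is $\delta>0$ such that
\[
 \|\chi\Wick{Q(\phi)}\|_{L^m(\mu_0;\cC^{-\alpha})}<\infty,\qquad
 \|\chi(\Wick{Q(\phi_\eps)}-\Wick{Q(\phi)})\|_{L^m(\mu_0;\cC^{-\alpha})}\lesssim\eps^\delta.
\]
In particular, the convergence also holds almost surely.
\item[(ii)] For bounded $\Lambda$, both $V_\Lambda$ and $e^{-V_\Lambda}$ lie in $L^m(\mu_0)$ for every $m<\infty$.
\end{enumerate}
\end{lem}

Part (i) is the standard second-moment and hypercontractivity computation; see \cite{DPD03,MW17} and the proof of \cite[Lemma~3.1]{RZZ17}. Part (ii) is Nelson's estimate \cite[Chapter~V]{S74}. The proofs are the same for $d>1$. Indeed, the covariance of $\Wick{\phi^\kappa}$ is $\kappa!$ times the $|\kappa|$th power of the Green function, and our assumption on $P$ gives the lower bound $\Wick{P(\phi_\eps)}\ge-C(1+C_\eps)^{n/2}$ used in Nelson's argument.

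\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We state the two ingredients here and prove them in the next two sections. The first concerns a general drift. Let $\Omega_0\subset\cD'$ be measurable, and let $b:\Omega_0\to\cD'$ and $N_z:\Omega_0\to[1,\infty)$ be measurable maps. Suppose that $\alpha,\beta>0$ satisfy $\alpha+\beta<2$ and that, for all $z\in\mathbb Z^2$ and $\phi,\phi'\in\Omega_0$,
\begin{align}
 \|\psi_z\phi\|_{\cC^{-\alpha}}+\|\psi_zb(\phi)\|_{\cC^{-\alpha}}&\le N_z(\phi),\label{eq:A1}\\
 \|\psi_z(b(\phi)-b(\phi'))\|_{\cC^{-\alpha}}&\le\big(N_z(\phi)+N_z(\phi')\big)\|\chi_z(\phi-\phi')\|_{\cC^\beta}.\label{eq:A2}
\end{align}
The right-hand side of \eqref{eq:A2} may be infinite. Write $\cL_bF=\frac12\operatorname{Tr}_{L^2}D^2F+DF[A\phi+b(\phi)]$.

\begin{prop}\label{prop:liouville}
There is $m=m(\alpha,\beta)<\infty$ with the following property. Let $a>0$, and let $\nu$ be a finite signed measure on $\Omega_0$ such that $\sup_z\int N_z^m\,d|\nu|<\infty$ and
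\begin{equation}\label{eq:adjoint}
 \int(a-\cL_b)F\,d\nu=0\qquad\text{for all }F\in\FC.
\end{equation}
Then $\nu=0$.
\end{prop}

\begin{prop}\label{prop:apriori}
For every polynomial $Q$ and $m<\infty$ there are $C,\delta>0$ such that, for every $z\in\mathbb Z^2$, every measure $\mu$ that is stationary in $B(z,10)$, and all $\eps'\le\eps$,
\begin{equation}\label{eq:apriori}
 \|\psi_z\Wick{Q(\phi_\eps)}\|_{L^m(\mu;\cC^{-1/4})}\le C,\qquad
 \|\psi_z(\Wick{Q(\phi_\eps)}-\Wick{Q(\phi_{\eps'})})\|_{L^m(\mu;\cC^{-1/4})}\le C\eps^\delta.
\end{equation}
The constants do not depend on $z$ or $\mu$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Omega_0$ be the set of $\phi$ for which $\psi_z\Wick{\phi_\eps^\kappa}$ converges in $\cC^{-1/4}$ for all $z$ and all $|\kappa|\le n-1$. On $\Omega_0$, put
\[
 b(\phi)=-\tfrac12\Wick{\nabla P(\phi)},\qquad N_z(\phi)=C_0\Big(1+\sum_{|\kappa|\le n-1}\|\psi_z\Wick{\phi^\kappa}\|_{\cC^{-1/4}}\Big),
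\]
with $C_0$ large. Since $\eps^\delta$ is summable along $\eps=2^{-j}$, Proposition~\ref{prop:apriori} gives
\begin{equation}\label{eq:Nmom}
 \mu(\Omega_0)=1,\qquad\sup_z\int N_z^m\,d\mu<\infty\quad\text{for all }m<\infty.
\end{equation}
In particular, $\cL F\in L^p(\mu)$ for $F\in\FC$.

We check \eqref{eq:A1} and \eqref{eq:A2} with $\alpha=\frac14$ and $\beta=\frac12$. The first is immediate. For the second, let $h=\chi_z(\phi-\phi')$. If $\|h\|_{\cC^{1/2}}\ge1$, then \eqref{eq:A2} follows from the triangle inequality and \eqref{eq:A1}. Otherwise, note that $\phi_\eps=\phi'_\eps+h_\eps$ on the support of $\psi_z$ and that $h_\eps\to h$ in $\cC^{1/3}$. By \eqref{eq:binom} and Lemma~\ref{lem:besov}(ii),
\[
 \psi_z\big(\Wick{\nabla P(\phi)}-\Wick{\nabla P(\phi')}\big)=\sum_{|\kappa|\ge1}\frac1{\kappa!}\psi_z\Wick{\partial^\kappa\nabla P(\phi')}\,h^\kappa .
\]
As $\cC^{1/2}$ is an algebra and $\|h\|_{\cC^{1/2}}<1$, the $\cC^{-1/4}$-norm of this sum is at most $N_z(\phi')\|h\|_{\cC^{1/2}}$ when $C_0$ is large. This proves \eqref{eq:A2}.

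The space $\FC$ is dense in $L^p(\mu)$ by the monotone class theorem. The operator $\cL$ respects $\mu$-classes. Indeed, if $F=0$ a.e., then (S3) applied to $F^2$ gives $DF=0$ a.e. Applying (S3) to $FG$ then gives $\int G\,\cL F\,d\mu=0$ for all $G\in\FC$, so $\cL F=0$ a.e.

For $\eta>0$, the function $j(x)=(x^2+\eta)^{p/2}$ is convex, and therefore
\[
 \int j'(F)\,\cL F\,d\mu\le\int\cL(j\circ F)\,d\mu=0.
\]
Letting $\eta\to0$, we get $\int|F|^{p-1}\operatorname{sgn}(F)\,\cL F\,d\mu\le0$. Thus $\cL$ is dissipative, and hence closable.

Finally, let $a>0$, and let $w\in L^{p'}(\mu)$ annihilate $(a-\cL)\FC$, where $p'\in(1,\infty]$ is the conjugate exponent. By \eqref{eq:Nmom} and H\"older's inequality, $\nu=w\mu$ satisfies the hypotheses of Proposition~\ref{prop:liouville}. So $w=0$, and $(a-\cL)\FC$ is dense. The range of $a-\bar\cL_p$ is closed by dissipativity, so it is all of $L^p(\mu)$.
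\end{proof}

\begin{rem}
Proposition~\ref{prop:liouville} requires neither a polynomial drift nor a sign condition. For example, let $b(\phi)$ be a multiple of $\operatorname{Im}\Theta(\phi)$, where $\Theta(\phi)=\lim e^{\beta_0^2C_\eps/2}e^{i\beta_0\phi_\eps}$ and $\beta_0^2<4\pi$. This is the sine-Gordon drift, and under $\mu_0$ it lies in $\cC^{-\alpha}_\loc$ for $\alpha>\beta_0^2/4\pi$ \cite{JSW18}. Choose such an $\alpha$, take $\alpha<\beta<1$, and let $\Omega_0$ be the set where $\phi_\eps$ and the approximations of $\Theta$ converge in $\cC^{-\alpha}_\loc$. Since $\Theta(\phi+h)=\Theta(\phi)e^{i\beta_0h}$ and $\|e^{i\beta_0h}-1\|_{\cC^\beta}\lesssim\|h\|_{\cC^\beta}$, conditions \eqref{eq:A1} and \eqref{eq:A2} hold with $N_z=C_0(1+\|\psi_z\phi\|_{\cC^{-\alpha}}+\|\psi_z\Theta(\phi)\|_{\cC^{-\alpha}})$. Hence $L^p$-uniqueness holds for every infinitesimally invariant measure satisfying \eqref{eq:Nmom}. We do not verify \eqref{eq:Nmom} for that model here.
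\end{rem}

\section{Estimates on the transport distance}\label{sec:transport}

This section proves Proposition~\ref{prop:liouville}. Suppose that $\nu\ne0$. Taking $F=1$ in \eqref{eq:adjoint} shows that the positive and negative parts $\nu^\pm$ have the same mass, and we normalize them to be probability measures. Let $\Pi$ be the set of couplings of $\nu^+$ and $\nu^-$. In an integral against $\pi\in\Pi$, a prime denotes evaluation at the second variable.

\subsection{A finite-dimensional inequality}
Given a seminorm $|\cdot|$ and $\delta,\tau>0$, put
\[
 h(x,y)=\frac{|x+\tau y|-|x|}{\tau(\delta+|x|)}.
\]
The triangle inequality gives $|h(x,y)|\le|y|/\delta$ and
\begin{equation}\label{eq:hLip}
 |h(x,y)-h(\tilde x,\tilde y)|\le\frac{|y-\tilde y|}\delta+\Big(\frac2{\tau\delta}+\frac{|y|}{\delta^2}\Big)|x-\tilde x|.
\end{equation}

\begin{lem}\label{lem:finite}
Let $(\mathcal V,|\cdot|)$ be a finite-dimensional normed space, let $X,U\in L^2(|\nu|;\mathcal V)$, and let $\Gamma\in\mathcal V\otimes\mathcal V$ be symmetric and nonnegative. Suppose that
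\begin{equation}\label{eq:finite}
 \int\Big(ag(X)-\tfrac12\Gamma:D^2g(X)-Dg(X)[U]\Big)\,d\nu=0\qquad\text{for all }g\in C_b^\infty(\mathcal V).
\end{equation}
Then, for all $\delta,\tau>0$,
\[
 a\inf_{\pi\in\Pi}\int\log\Big(1+\frac{|X-X'|}\delta\Big)d\pi\le\sup_{\pi\in\Pi}\int h(X-X',U-U')\,d\pi.
\]
\end{lem}

\begin{proof}
Put $c(x)=\log(1+|x|/\delta)$, so that $c(x-x')$ is a metric on $\mathcal V$. Let $\xi$ have a nondegenerate Gaussian law $\mathsf G$ on $\mathcal V$. For $\eta>0$, let $\sigma^\pm$ be the law of $x=X+\eta\xi$ under $\nu^\pm\otimes\mathsf G$.

We apply the Kantorovich--Rubinstein theorem \cite[Theorem~5.10]{Vil09}. The minimum $K_\eta$ of $\int c(x-x')$ over couplings of $\sigma^+$ and $\sigma^-$ equals the maximum of $\int f\,d(\sigma^+-\sigma^-)$ over functions with $f(x)-f(x')\le c(x-x')$, and both are attained. Fix a maximizer $f$. Lift an optimal coupling, by disintegration, to a coupling $\tilde\pi$ of $\nu^+\otimes\mathsf G$ and $\nu^-\otimes\mathsf G$. Then
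\begin{equation}\label{eq:contact}
 f(x)-f(x')=c(x-x')\qquad\tilde\pi\text{-a.e.}
\end{equation}

Let $g(y)=\E f(y+\eta\xi)$. Since $f$ is Lipschitz, $g$ is smooth and its derivatives of positive order are bounded. A cutoff argument shows that \eqref{eq:finite} holds for this $g$. Every translate of $f$ is admissible in the dual problem. Hence $y\mapsto\int g(X+y)\,d\nu$ attains its maximum $K_\eta$ at $y=0$, and so $\int\Gamma:D^2g(X)\,d\nu\le0$. The measures $\sigma^\pm$ are absolutely continuous, so Rademacher's theorem shows that $f$ is differentiable at $x$ and at $x'$, $\tilde\pi$-a.e. Thus \eqref{eq:finite} yields
\[
 aK_\eta\le\int Dg(X)[U]\,d\nu=\int\big(Df(x)[U]-Df(x')[U']\big)\,d\tilde\pi .
\]
By \eqref{eq:contact}, the last integrand is at most
\[
 \limsup_{t\downarrow0}\frac{c(x-x'+t(U-U'))-c(x-x')}t\le h(x-x',U-U').
\]
Here we used the concavity of the logarithm, and then the convexity of the norm.

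The image of $\tilde\pi$ on $\Omega_0\times\Omega_0$ belongs to $\Pi$. By \eqref{eq:hLip} and the Lipschitz continuity of $c$, replacing $x-x'$ by $X-X'$ changes both $K_\eta=\int c(x-x')\,d\tilde\pi$ and $\int h\,d\tilde\pi$ by $O(\eta)$. Letting $\eta\to0$ completes the proof.
\end{proof}

\subsection{A dissipative coupling}
Fix $\gamma$ with $\beta<\gamma<2-\alpha$. Iterating Lemma~\ref{lem:heat}, we find $\omega\ge1$ such that $\|e^{tA}f\|_\gamma\lesssim e^{(\omega-1)t}\|f\|_\gamma$ for all $t\ge0$. For $0\le\sigma\le1$, define
\[
 \|f\|_{*,\sigma}=\int_\sigma^\infty e^{-\omega t}\|e^{tA}f\|_\gamma\,dt,\qquad\|f\|_*=\|f\|_{*,0}.
\]
Fix also $\alpha'\in(\alpha,2-\gamma)$. Lemma~\ref{lem:heat} gives
\begin{equation}\label{eq:star}
 \|f\|_*\lesssim\|f\|_{-\alpha'}\lesssim\|f\|_{-\alpha},\qquad 0\le\|f\|_*-\|f\|_{*,\sigma}\lesssim\sigma^{1-(\alpha+\gamma)/2}\|f\|_{-\alpha},
\end{equation}
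as well as $\|f\|_{*,\sigma}\le C_{\sigma,s}\|f\|_s$ for all $\sigma>0$ and $s\in\R$.

Set
\[
 q=1+\frac2{\gamma-\beta},\qquad m=4q.
\]
By \eqref{eq:A1} and the moment assumption, $\|\phi\|_{-\alpha}$ and $\|b(\phi)\|_{-\alpha}$ belong to $L^2(|\nu|)$. We write
\[
 u=\phi-\phi',\qquad v=b(\phi)-b(\phi'),\qquad \cK_\delta=\inf_{\pi\in\Pi}\int\log\Big(1+\frac{\|u\|_*}\delta\Big)d\pi.
\]

\begin{lem}\label{lem:coupling}
There is $c_0>0$ such that, for every $\delta>0$, some $\pi\in\Pi$ satisfies
\begin{equation}\label{eq:coupling}
 a\cK_\delta+c_0\int\frac{\|u\|_\gamma}{\delta+\|u\|_*}\,d\pi\le\omega+\int\frac{\|v\|_*}{\delta+\|u\|_*}\,d\pi<\infty.
\end{equation}
\end{lem}

\begin{proof}
Fix $\delta>0$. For $0<\sigma<1$, define $\cK_{\delta,\sigma}$ as $\cK_\delta$, and $h_\sigma$ as $h$, using the seminorm $\|\cdot\|_{*,\sigma}$.

\emph{Step 1: removing the projection.} Let $\mathcal V$ be the range of $Q_k$ modulo the null space of $\|\cdot\|_{*,\sigma}$. Put $X=Q_k\phi$ and $U=Q_k(A\phi+b(\phi))$. For $g\in C_b^\infty(\mathcal V)$ we have $g(X)\in\FC$. So \eqref{eq:adjoint} gives \eqref{eq:finite} with $\Gamma=\sum_iQ_ke_i\otimes Q_ke_i$, where $(e_i)$ is an orthonormal basis of $L^2$.

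By Lemma~\ref{lem:Q} and dominated convergence, $\|X-\phi\|_{*,\sigma}$ and $\|U-A\phi-b(\phi)\|_{*,\sigma}$ tend to zero in $L^2(|\nu|)$ as $k\to\infty$. By \eqref{eq:hLip} and the Cauchy--Schwarz inequality, the integrals in Lemma~\ref{lem:finite} converge uniformly in $\pi\in\Pi$. Therefore
\[
 a\cK_{\delta,\sigma}\le\sup_{\pi\in\Pi}\int h_\sigma(u,Au+v)\,d\pi.
\]

\emph{Step 2: the limit $\tau\to0$.} By Lemma~\ref{lem:heat}, $\|u+\tau Au-e^{\tau A}u\|_{*,\sigma}\le C_\sigma\tau^2\|u\|_{-\alpha}$, and $t\mapsto\|e^{tA}u\|_\gamma$ is Lipschitz on $[\sigma,1]$ with constant $C_\sigma\|u\|_{-\alpha}$. Also $\|e^{\tau A}u\|_{*,\sigma}=e^{\omega\tau}\|u\|_{*,\sigma+\tau}$. Hence, for small $\tau$,
\[
 \frac{\|u+\tau(Au+v)\|_{*,\sigma}-\|u\|_{*,\sigma}}\tau\le\omega\|u\|_{*,\sigma}-e^{-\omega\sigma}\|e^{\sigma A}u\|_\gamma+\|v\|_*+C_\sigma\tau\|u\|_{-\alpha}.
\]
Letting $\tau\to0$, we obtain
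\begin{equation}\label{eq:step2}
 a\cK_{\delta,\sigma}\le\omega+\sup_{\pi\in\Pi}\int\frac{\|v\|_*-e^{-\omega\sigma}\|e^{\sigma A}u\|_\gamma}{\delta+\|u\|_{*,\sigma}}\,d\pi.
\end{equation}

\emph{Step 3: the limit $\sigma\to0$.} Choose $\pi_\sigma$ attaining the supremum in \eqref{eq:step2} up to an error $\sigma$. By Lemma~\ref{lem:heat}, there is $c_0>0$ such that $e^{-\omega\sigma}\|e^{\sigma A}u\|_\gamma\ge c_0\|e^{\sigma_0A}u\|_\gamma$ whenever $\sigma\le\sigma_0\le1$. Together with \eqref{eq:star} and the Cauchy--Schwarz inequality, this gives, for fixed $\sigma_0$ and $\sigma\to0$,
\begin{equation}\label{eq:step3}
 a\cK_\delta+c_0\int\frac{\|e^{\sigma_0A}u\|_\gamma}{\delta+\|u\|_*}\,d\pi_\sigma\le\omega+\int\frac{\|v\|_*}{\delta+\|u\|_*}\,d\pi_\sigma+o(1).
\end{equation}

Let $E$ be the closure of $C_c^\infty$ in the norm $\|\cdot\|_{-\alpha'}$. It is a separable Banach space, and it contains every $f$ with $\|f\|_{-\alpha}<\infty$. Through the injection $\phi\mapsto(\phi,b(\phi))$, we regard $\nu^\pm$ as Borel measures on $E\times E$. Then $\Pi$ is weakly compact, so $\pi_\sigma\to\pi\in\Pi$ along a sequence $\sigma\to0$. Both integrands in \eqref{eq:step3} are continuous on $(E\times E)^2$ and bounded in $L^2(\pi_\sigma)$ uniformly in $\sigma$. Thus \eqref{eq:step3} holds for $\pi$, with no error term, for every $\sigma_0$. Finally, $\|u\|_\gamma\le\liminf_{\sigma_0\to0}\|e^{\sigma_0A}u\|_\gamma$ by lower semicontinuity, and Fatou's lemma gives \eqref{eq:coupling}.
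\end{proof}

\subsection{Proof of Proposition~\ref{prop:liouville}}
We show that $\cK_\delta$ grows more slowly than $\log(1/\delta)$ as $\delta\to0$, and that this forces $\nu=0$.

By Lemma~\ref{lem:heat}, $\|u\|_\beta\lesssim t^{(\gamma-\beta)/2}\|u\|_\gamma+\|e^{tA}u\|_\gamma$ for $t\le1$. Averaging over $t\in(0,T)$ gives
\begin{equation}\label{eq:interp}
 \|u\|_\beta\lesssim T^{(\gamma-\beta)/2}\|u\|_\gamma+T^{-1}\|u\|_*,\qquad0<T\le1.
\end{equation}
For $R\ge1$, put
\[
 M_R=\max_{|z|\le R}(N_z+N_z'),\qquad S_R=\sum_{|z|>R}e^{-|z|}(N_z+N_z').
\]
We use \eqref{eq:A2} for $|z|\le R$ and \eqref{eq:A1} for $|z|>R$. Then we apply \eqref{eq:interp} with $T$ a small multiple of $M_R^{-2/(\gamma-\beta)}$. This gives
\[
 \|v\|_*\le C\|v\|_{-\alpha}\le CM_R\|u\|_\beta+CS_R\le c_0\|u\|_\gamma+CM_R^q\|u\|_*+CS_R.
\]
Insert this in \eqref{eq:coupling} and cancel the term containing $c_0$, which is finite. We get
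\[
 a\cK_\delta\le\omega+C\int M_R^q\,d\pi+\frac C\delta\int S_R\,d\pi.
\]
The moment assumption gives $\int M_R^q\,d\pi\lesssim(R^2)^{q/m}=R^{1/2}$ and $\int S_R\,d\pi\lesssim e^{-R/2}$, with constants independent of $\pi$. With $\delta=e^{-R/2}$, we conclude that
\begin{equation}\label{eq:upper}
 \cK_\delta\lesssim R^{1/2}.
\end{equation}

On the other hand, for every test function $l$,
\[
 |\langle u,l\rangle|=\Big|\int_0^\infty e^{-\omega t}\langle e^{tA}u,(\omega-A)l\rangle\,dt\Big|\le C_l\|u\|_*.
\]
So every $F\in\FC$ satisfies $|F(\phi)-F(\phi')|\le C_F\min(1,\|u\|_*)$. By concavity, $\log(1+r/\delta)\ge\min(1,r)\log(1+1/\delta)$ for $r\ge0$. Integrating against an arbitrary coupling and using \eqref{eq:upper}, we obtain
\[
 \Big|\int F\,d\nu\Big|\le\frac{C_F\,\cK_\delta}{\log(1+1/\delta)}\lesssim R^{-1/2}.
\]
Letting $R\to\infty$ shows that $\nu$ annihilates $\FC$. This contradicts $\nu\ne0$.\qed

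\section{A priori estimates}\label{sec:apriori}

We now prove Proposition~\ref{prop:apriori}. By translation we may take $z=0$. Let $O=B(0,10)$, and let $\mu$ be stationary in $O$. No constant in this section depends on $\mu$.

\subsection{A stationary weak solution}
We use the following case of the superposition principle \cite[Theorem~2.5]{Tre16}. Let $\Gamma$ be a constant nonnegative $k\times k$ matrix, $\sigma$ a probability measure on $\R^k$, and $\mathsf b\in L^1(\sigma;\R^k)$. Suppose that $\int(\frac12\Gamma:D^2g+\mathsf b\cdot\nabla g)\,d\sigma=0$ for all $g\in C_c^\infty(\R^k)$. Then, on any bounded time interval, the martingale problem for this operator has a continuous solution whose one-time marginals all equal $\sigma$.

\begin{lem}\label{lem:process}
There are measurable processes $(\Phi_t)_{t\in[0,3]}$ and $(Z_t)_{t\in[0,3]}$ on a common probability space with the following properties. For each $t$, $\Phi_t$ has the law of $\phi|_O$ under $\mu$, and $Z_t$ has law $\mu_0$. Almost surely, $Y=\Phi-Z|_O$ belongs to $L^2_\loc((0,3);H^1_\loc(O))$ and solves
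\begin{equation}\label{eq:Y}
 2\partial_tY=(\Delta-1)Y-\mathcal R\quad\text{in }(0,3)\times O,\qquad \mathcal R_t=\Wick{\nabla P(\Phi_t)}.
\end{equation}
Moreover, $\mathcal R\in L^2((0,3);H^{-1}_\loc(O))$ and, for a.e.\ $t$,
\begin{equation}\label{eq:R}
 \mathcal R_t=\nabla P(Y_t)+\sum_{1\le|\kappa|\le n-1}\frac1{\kappa!}\Wick{Z_t^\kappa}\,\partial^\kappa\nabla P(Y_t).
\end{equation}
\end{lem}

\begin{proof}
Let $(l_i)$ be sequentially dense in $C_c^\infty(O;\R^d)$. The coordinates $x_i=\langle\phi,l_i\rangle$ determine $\phi|_O$ measurably. So $\mathsf b_i=\langle A\phi-\frac12\Wick{\nabla P(\phi)},l_i\rangle$ is a function of $x=(x_i)$, and it is square integrable by (S2). Put $\mathsf b_i^k=\E_\mu[\mathsf b_i\mid x_1,\dots,x_k]$.

By (S3) and the superposition principle, there is a continuous process $x^k$ whose one-time marginals equal the law of $(x_1,\dots,x_k)$, and such that
\[
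 M_i^k(t)=x_i^k(t)-x_i^k(0)-\int_0^t\mathsf b_i^k(x^k(s))\,ds,\qquad i\le k,
\]
are Brownian motions with covariance matrix $(\langle l_i,l_j\rangle)$. Set the remaining coordinates equal to zero. Since $\E\int_0^3|\mathsf b_i^k(x^k(s))|^2ds\le3\|\mathsf b_i\|_{L^2(\mu)}^2$, the laws of $(x^k,M^k)$ are tight in $C([0,3];\R^{\mathbb N})^2$. Let $(x,M)$ be a limit point. Each $x(t)$ has the law of the coordinates under $\mu$, and so defines $\Phi_t$.

If $g$ is a bounded continuous function of finitely many coordinates, then for large $k$
\[
 \E\Big|x_i^k(t)-x_i^k(0)-\int_0^tg(x^k(s))\,ds-M_i^k(t)\Big|\le3\|\mathsf b_i^k-g\|_{L^1(\mu)}.
\]
By martingale convergence, $\mathsf b_i^k\to\mathsf b_i$ in $L^1(\mu)$. Let $k\to\infty$, and then let $g\to\mathsf b_i$ in $L^1(\mu)$. This gives
\[
 x_i(t)=x_i(0)+\int_0^t\mathsf b_i(x(s))\,ds+M_i(t).
\]

Enlarge the probability space so that $M_i(t)=W_t(l_i)$ for a two-sided cylindrical Wiener process $W$ on $L^2(\R^2;\R^d)$. Put $Z_t=\int_{-\infty}^te^{(t-s)A}dW_s$, which has law $\mu_0$. By (S2), both $Y$ and $\mathcal R$ lie in $L^2((0,3);H^{-1}_\loc(O))$ almost surely. Subtracting the equations for $\Phi$ and $Z$, and using the density of $(l_i)$, we get \eqref{eq:Y}.

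Multiply $Y$ by a smooth space-time cutoff. The product solves the heat equation with right-hand side in $L^2_tH^{-2}$, so it lies in $L^2_tL^2$. A second application of this argument gives $Y\in L^2_\loc H^1_\loc$.

For a.e.\ $t$, we therefore have $Y_t\in H^1_\loc(O)$. By the Sobolev embedding, every polynomial of $(Y_t)_\eps$ converges in $W^{1,3/2}_\loc(O)$ to the same polynomial of $Y_t$. Now \eqref{eq:R} follows from \eqref{eq:binom} and Lemmas~\ref{lem:free}(i) and~\ref{lem:besov}(i).
\end{proof}

\subsection{The local energy estimate}
We write $\langle y\rangle=(1+|y|^2)^{1/2}$.

\begin{lem}\label{lem:energy}
For every integer $r\ge0$,
\[
 \E\int_1^2\!\!\int_{B(0,5)}\langle Y\rangle^r\big(|\nabla Y|^2+\langle Y\rangle^n\big)\,dx\,dt\le C_r.
\]
\end{lem}

\begin{proof}
Choose $\zeta\in C_c^\infty((0,3)\times B(0,9))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[1,2]\times B(0,5)$. Choose $\tilde\chi\in C_c^\infty(O)$ equal to one on $B(0,9)$. Put
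\[
 \ell=r+n,\qquad\theta=\frac1{n+2},\qquad\Xi_t=1+\sum_{1\le|\kappa|\le n-1}\|\tilde\chi\Wick{Z_t^\kappa}\|_{\cC^{-\theta/2}}.
\]
As we only know that $Y\in L^2_\loc H^1_\loc$, we truncate the test function. For $L\ge1$ and $s=\langle y\rangle$, let
\[
 g(y)=\Big(\frac s{1+s/L}\Big)^r,\qquad G(y)=g(y)y.
\]
Then $g\le\min(s,L)^r$ and $gI\le DG\le(1+r)gI$. Also $G=\nabla H$ for a radial function $H$ with $0\le H\le gs^2$. Below, $g$ and $s$ are evaluated at $Y$, and no constant depends on $L$.

Since $G$ is Lipschitz and $\partial_tY\in L^2_\loc H^{-1}_\loc$, we may test \eqref{eq:Y} with $\zeta^\ell G(Y)$ and use the chain rule. After integrating by parts and dropping the nonnegative mass term, we get
\begin{equation}\label{eq:tested}
 \int_0^3\Big(J_t+\langle\mathcal R_t,\zeta^\ell G(Y_t)\rangle\Big)dt\le\iint H(Y)\,(2\partial_t+\Delta)\zeta^\ell\le C\iint\zeta^{\ell-2}gs^2,
\end{equation}
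where
\[
 J_t=\int\zeta^\ell g|\nabla Y_t|^2\,dx.
\]
Put also
\[
 I_t=\int\zeta^\ell gs^n\,dx,\qquad\mathcal S_t=1+I_t+J_t.
\]
These are finite for a.e.\ $t$. We estimate the terms of \eqref{eq:tested} at such a time.

\emph{The leading term.} Euler's identity and the assumption on $P$ give $y\cdot\nabla P(y)\ge c\langle y\rangle^n-C$. Hence
\begin{equation}\label{eq:coercive}
 \int\zeta^\ell\,\nabla P(Y)\cdot G(Y)\,dx\ge cI_t-C.
\end{equation}

\emph{The cutoff terms.} For $0<\eta<1$, we have pointwise
\begin{equation}\label{eq:cutoff}
 \zeta^{\ell-2}gs^2\le\eta\,\zeta^\ell gs^n+C_\eta,\qquad\zeta^{\ell-1}gs^{n-1}\le\zeta^\ell gs^n+1.
\end{equation}
Since $n\ge4$, the first inequality is clear where $\eta(\zeta s)^2\ge1$. Elsewhere its left-hand side is at most $(\zeta s)^{r+2}\le C_\eta$. For the second, distinguish in the same way between $\zeta s\ge1$ and $\zeta s<1$.

\emph{The rough terms.} Each remaining term from \eqref{eq:R} has the form $\langle\Wick{Z_t^\kappa},\zeta^\ell F(Y)\rangle$, where $F=G\cdot\partial^\kappa\nabla P/\kappa!$ and $|\kappa|\ge1$. We have $|F|\lesssim gs^{n-1}$ and $|\nabla F|\lesssim gs^{n-2}$. Take a smooth dyadic partition of unity $(\vartheta_j)_{j\ge0}$ on $[1,\infty)$, with $\vartheta_j$ supported where $s\simeq2^j$, and put $f_j=\zeta^\ell F(Y)\vartheta_j(s)$. Then
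\begin{align*}
 \|f_j\|_{L^1}&\lesssim2^{-j}I_t,\\
 \|\nabla f_j\|_{L^1}&\lesssim\int_{\{s\simeq2^j\}}\big(\zeta^\ell gs^{n-2}|\nabla Y|+\zeta^{\ell-1}gs^{n-1}\big)\,dx\lesssim2^{jn/2}\mathcal S_t,
\end{align*}
by the Cauchy--Schwarz inequality and \eqref{eq:cutoff}. Lemma~\ref{lem:besov}(i) and the choice of $\theta$ give
\[
 \|f_j\|_{B^{\theta/2}_{1,1}}\lesssim2^{-j(1-\theta)+jn\theta/2}\mathcal S_t=2^{-j/2}\mathcal S_t.
\]
Using only $s\lesssim2^j$ on the support of $f_j$, we also have $\|f_j\|_{W^{1,1}}\lesssim2^{j\ell}\mathcal S_t^{1/2}$. Apply the first bound for $j>j_0$ and the second for $j\le j_0$, where $2^{j_0/2}\simeq\Xi_t/\eta$. By duality and Young's inequality,
\begin{equation}\label{eq:rough}
 |\langle\Wick{Z_t^\kappa},\zeta^\ell F(Y)\rangle|\le C\,\Xi_t\big(2^{-j_0/2}\mathcal S_t+2^{j_0\ell}\mathcal S_t^{1/2}\big)\le C\eta\,\mathcal S_t+C_\eta\Xi_t^{4\ell+2}.
\end{equation}

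Choose $\eta$ small. Then \eqref{eq:coercive}--\eqref{eq:rough} show that, for a.e.\ $t$,
\[
 c\,\mathcal S_t\le J_t+\langle\mathcal R_t,\zeta^\ell G(Y_t)\rangle-C\int\zeta^{\ell-2}gs^2\,dx+C'\,\Xi_t^{4\ell+2},
\]
where $C$ is the constant in \eqref{eq:tested}. Integrating in time and using \eqref{eq:tested}, we obtain $\int_0^3\mathcal S_t\,dt\lesssim\int_0^3\Xi_t^{4\ell+2}dt$. Let $L\to\infty$ by monotone convergence, take expectations, and apply Lemma~\ref{lem:free}(i).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:apriori}}
Let $\chi\in C_c^\infty(B(0,3))$ equal one on the support of $\psi_0$. For a polynomial $S$, put $f=\chi S(Y)$ and $f_\eps=\chi S(Y_\eps)$. In the next paragraph, Lebesgue norms are taken jointly over the probability space and $[1,2]\times B(0,3)$. The exponent $\delta>0$ may change from line to line.

By Lemma~\ref{lem:energy}, $Y$ and $Y_\eps$ are bounded in every $L^k$, $k<\infty$. Their gradients are bounded in $L^2$, and $\|Y-Y_\eps\|_{L^2}\lesssim\eps$. By H\"older's inequality, $f$ and $f_\eps$ are bounded in every $L^k$, their gradients are bounded in $L^{3/2}$, and $\|f-f_\eps\|_{L^k}\lesssim\eps^\delta$ with $\delta=\delta(k)$. Lemma~\ref{lem:besov}(iii) and one more application of H\"older's inequality give, for every $M\ge10$,
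\begin{equation}\label{eq:frac}
 \E\int_1^2\|f\|^M_{B^{1/M}_{M,\infty}}dt\lesssim1,\qquad\E\int_1^2\|f-f_\eps\|^M_{B^{1/M}_{M,\infty}}dt\lesssim\eps^\delta.
\end{equation}

By \eqref{eq:binom},
\[
 \psi_0\Wick{Q(\Phi_\eps)}=\sum_\kappa\frac1{\kappa!}\big(\psi_0\Wick{Z_\eps^\kappa}\big)\big(\chi\,\partial^\kappa Q(Y_\eps)\big).
\]
By Lemma~\ref{lem:besov}(ii), multiplication maps $\cC^{-1/(2M)}\times B^{1/M}_{M,\infty}$ continuously into $\cC^{-5/(2M)}\subset\cC^{-1/4}$. Combine this with \eqref{eq:frac}, Lemma~\ref{lem:free}(i) and the Cauchy--Schwarz inequality. We obtain both bounds of \eqref{eq:apriori} for $\Phi_t$, with $m=M/2$, after averaging over $t\in[1,2]$. Each $\Phi_t$ has the law of $\phi|_O$ under $\mu$, and $M$ is arbitrarily large. This proves the proposition.\qed

\section{Gibbs measures}\label{sec:gibbs}

It remains to prove Theorem~\ref{thm:gibbs}. We will establish the identity
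\begin{equation}\label{eq:ibp1}
 \int DF(\phi)[h]\,d\mu=\int F(\phi)\big\langle(1-\Delta)\phi+\Wick{\nabla P(\phi)},h\big\rangle\,d\mu
\end{equation}
for $F\in\FC$ and test functions $h$. Let $G=g(\langle\cdot,l_1\rangle,\dots,\langle\cdot,l_m\rangle)$. Applying \eqref{eq:ibp1} to $F\,\partial_ig$ with $h=l_i$ and summing over $i$ gives \eqref{eq:ibp}. The case $F=1$ of \eqref{eq:ibp} is (S3).

\begin{lem}\label{lem:local}
Let $\Lambda$ be an open disc, and let $\mu=\rho e^{-V_\Lambda}\mu_0$ be a probability measure, where $\rho\in L^4(\mu_0)$ satisfies \eqref{eq:rho}. Then \eqref{eq:ibp1} holds for $h\in C_c^\infty(\Lambda;\R^d)$, and $\mu$ is stationary in $\Lambda$.
\end{lem}

\begin{proof}
The density of $\mu$ lies in $L^2(\mu_0)$, so (S1) and (S2) follow from Lemma~\ref{lem:free}. By the Cameron--Martin formula and \eqref{eq:rho},
\[
 \int F(\phi+th)\,d\mu=\int F\rho\exp\Big(-V_\Lambda(\phi-th)+t\langle\phi,(1-\Delta)h\rangle-\frac{t^2}2\langle h,(1-\Delta)h\rangle\Big)d\mu_0.
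\]
By \eqref{eq:binom}, $V_\Lambda(\phi-th)$ is a polynomial in $t$ whose coefficients have all moments, and its linear term is $-t\langle\Wick{\nabla P(\phi)},h\rangle$. By Lemma~\ref{lem:free}(ii), the Cameron--Martin formula and H\"older's inequality, the $t$-derivative of the integrand on the right is bounded in $L^2(\mu_0)$ for $|t|\le1$. We may therefore differentiate at $t=0$. This gives \eqref{eq:ibp1}, and hence (S3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
We first observe that $\mu$ is the limit, in finite-dimensional distributions, of measures $\mu_k$ that satisfy the hypotheses of Lemma~\ref{lem:local} in discs $O_k$ exhausting $\R^2$. For a cutoff limit, take discs $O_k\subset\Lambda_k$ and $\rho=Z_k^{-1}e^{-V_{\Lambda_k\setminus O_k}}$. For a Gibbs measure, take $O_k=B(0,k)$ and let $\mu_k$ be the normalization of
\[
 \min(\rho_{O_k},K_k)\,e^{-V_{O_k}}\mu_0.
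\]
The truncated function still satisfies \eqref{eq:rho}. We choose $K_k$ so large that the laws of $\phi|_{O_k}$ under $\mu_k$ and $\mu$ differ by at most $1/k$ in total variation.

For each $z$, Proposition~\ref{prop:apriori} applies to $\mu_k$ once $k$ is large, with constants independent of $k$. Taking $Q$ linear shows that, for fixed $\eps$ and compact $K$, the laws of $\phi_\eps|_K$ under $\mu_k$ are tight in $C(K)$. Hence any finite family of the variables $\phi_\eps|_K$ and $\langle\phi,l\rangle$ converges jointly in law. The norms in \eqref{eq:apriori} are continuous functions of such variables, so Fatou's lemma shows that $\mu$ satisfies \eqref{eq:apriori} for every $z$. This gives (S1) and (S2).

Finally, fix $F$ and $h$. By Lemma~\ref{lem:local} and \eqref{eq:apriori}, for all large $k$,
\[
 \Big|\int DF[h]\,d\mu_k-\int F\,\big\langle(1-\Delta)\phi+\Wick{\nabla P(\phi_\eps)},h\big\rangle\,d\mu_k\Big|\le C\eps^\delta,
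\]
with $C$ independent of $k$ and $\eps$. The integrands are uniformly integrable by \eqref{eq:apriori}. Letting $k\to\infty$ and then $\eps\to0$ proves \eqref{eq:ibp1} for $\mu$, and with it \eqref{eq:ibp} and (S3).
\end{proof}

\begin{rem}
The same bounds show that the cutoff measures are tight in $H^{-1}_\loc$. Cutoff limits, and hence stationary measures, therefore exist for every $P$ considered here.
\end{rem}

\end{document}
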